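\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{enumitem}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\supp}{Supp}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{quest}{Question}
\numberwithin{equation}{section}

\title{A Multidimensional Birkhoff Theorem for Symplectic Twist Maps and Convex Billiards}
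\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $F$ be an exact symplectic twist map of $\T^d\times\R^d$ with a superlinear generating function, or a composition of such maps. We prove that every $F$-invariant Lagrangian torus which is not null-homologous is a graph over $\T^d$. Nothing is assumed on the dynamics on the torus, and $F$ need not come from a convex Hamiltonian. For $d=2$, superlinearity can be replaced by the condition that the torsion has positive determinant. The same argument applies to billiards in strictly convex bodies of any dimension, and to a class of $C^0$ Lagrangians.
\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

\subsection{Overview}

Birkhoff \cite{Bir22} proved that the essential invariant circles of a conservative twist map of the annulus are Lipschitz graphs. The theorem turns a topological object into the graph of a function, and it is the reason why variational criteria can rule out all such circles at once.\\

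The problem of extending it to symplectic twist maps of $\T^d\times\R^d$ goes back to Herman, Bialy and Polterovich. Herman \cite{Her89} obtained a priori Lipschitz bounds for the invariant Lagrangian \emph{graphs} of positive twist maps, and showed that the theory breaks down when the twist is indefinite. The converse KAM theory of MacKay, Meiss and Stark \cite{MMS89} also deals with graphs. Bialy and Polterovich \cite{BP92a,BP92b} proved that an invariant Lagrangian torus homologous to the zero section is a graph, provided that the dynamics on the torus satisfies a recurrence assumption.\\

For Tonelli Hamiltonian flows, this assumption has since been removed. Arnaud \cite{Arn10} treated autonomous flows, and her theorem was extended to Lipschitz Lagrangians by Bernard and dos Santos \cite{BdS12} and by Amorim, Oh and dos Santos \cite{AOdS18}. Arnaud and Venturelli \cite{AV17} treated time-periodic flows. Charfi \cite{Cha25} replaced invariance by a convergence condition in positive and negative times, and Charfi and Trifa \cite{CT26} reached a class of $C^0$ Lagrangians.\\

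These theorems apply to a twist map only once it is written as the time-one map of a Tonelli Hamiltonian. This can be done for $d=1$ by a theorem of Moser \cite{Mos86}, and for $d\geq2$ under a symmetry assumption on the torsion \cite{BP92a} (see also \cite{Gol01}). No such interpolation theorem is available for general twist maps. To our knowledge, the problem has therefore remained open in its original discrete setting. We solve it here.\\

As in \cite{Arn10,AV17}, we compare a Liouville primitive $h$ of the invariant Lagrangian with its graph selector $u$, a tool due to Sikorav and Chaperon \cite{Cha91} which was brought into Aubry--Mather theory in \cite{PPS03}. The difference $h-u$ should increase along orbits, and vanish wherever it is stationary. In continuous time, both facts are read from the Hamilton--Jacobi equation. The second one uses that the points of a strictly convex energy level are extremal. A twist map has no energy level, and its generating function need not be convex in either variable.\\

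The new ingredient is Proposition \ref{Calibration}. It gives an inequality between the selectors of a Lagrangian and of its image, and shows that \emph{equality can only occur at a point of the Lagrangian at which $h=u$}. Its proof is a deformation argument which uses no convexity. We construct the selectors with Guillermou's sheaf quantization \cite{Gui23}, so that the torus does not have to be Hamiltonian isotopic to a graph.

\subsection{Notations and Main Results}

Let $M$ be a closed connected Riemannian manifold of dimension $d$. We write $z=(q,p)$ for the points of $T^*M$, and $\lambda=p\,dq$ for the Liouville form. The phase space is
\begin{equation}
\cU=\{(q,p)\in T^*M \;|\; \Vert p\Vert<r\},\qquad 0<r\leq+\infty.
\end{equation}
A Lagrangian submanifold $\cL$ is \textit{exact} if $\lambda_{|\cL}=dh$ for a function $h$, called a \textit{primitive}.

\begin{defi}
A \textit{twist map} is a $C^1$ diffeomorphism $F:(q,p)\mapsto(Q,P)$ of $\cU$ such that
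\begin{enumerate}[label=\roman*.]
\item $F^*\lambda-\lambda=dS$ for some function $S:\cU\to\R$, called the \textit{generating function};
\item the map $(q,p)\mapsto(q,Q)$ is a local diffeomorphism from $\cU$ to $M\times M$.
\end{enumerate}
\end{defi}

We use $(q,Q)$ as local coordinates on $\cU$, and denote the corresponding partial differentials by $\partial_1$ and $\partial_2$. In these coordinates $S$ is of class $C^2$, and
\begin{equation}\label{Gen}
p=-\partial_1S,\qquad P=\partial_2S.
\end{equation}

\begin{defi}\label{DefTorus}
Let $F$ be a twist map of $T^*\T^d=\T^d\times\R^d$ homotopic to the identity, and fix a lift of $F$ to $\R^{2d}$. We say that $F$ is
\begin{itemize}
\item a \textit{global twist map} if $(q,p)\mapsto(q,Q)$ is a diffeomorphism of $\R^{2d}$;
\item \textit{globally positive} if it is a global twist map and $S(q,Q)/\Vert Q-q\Vert\to+\infty$ as $\Vert Q-q\Vert\to\infty$;
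\item \textit{locally positive} if $\partial_{11}S$ is positive definite outside a compact subset of $T^*\T^d$.
\end{itemize}
\end{defi}

Positivity conditions of both kinds appear in \cite{Her89}. A global twist map satisfying the usual uniform condition $\partial_{12}S(v,v)\leq-\kappa\Vert v\Vert^2$, with $\kappa>0$, is globally positive \cite{MMS89}. Here is our main result.

\begin{theo}\label{MainTheorem}
Let $F$ be a finite composition of globally or locally positive twist maps of $T^*\T^d$. Let $\cL$ be a $C^1$ Lagrangian torus whose class in $H_d(T^*\T^d;\Z)$ is non-zero. If $F(\cL)=\cL$, then $\cL$ is the graph of a $C^1$ closed $1$-form.
\end{theo}

For four-dimensional maps, no positivity has to be assumed beyond the sign of a determinant.

\begin{cor}\label{CorTwo}
Let $F$ be a global twist map of $T^*\T^2$ with $\det\partial_pQ>0$. Then every $F$-invariant $C^1$ Lagrangian torus with non-zero homology class is a $C^1$ graph.
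\end{cor}

Without the homological assumption, the only exceptions are resonant.

\begin{cor}\label{CorRes}
Let $F$ be as in Theorem \ref{MainTheorem}, and let $\cL$ be an $F$-invariant $C^1$ Lagrangian torus which is not a graph. Then there exist $k\in\Z^d\setminus\{0\}$ and $l\in\Z$ such that $k\cdot q_n-ln$ is bounded along every lifted orbit $(q_n,p_n)_{n\in\Z}$ of $\cL$.
\end{cor}

Theorem \ref{MainTheorem} follows from a statement which holds on any base and for less regular objects. It requires two definitions.

\begin{defi}\label{DefPositive}
A twist map of $\cU$ is \textit{positive} if there is a $C^1$ function $\rho:\cU\to\R$ with compact sublevel sets such that $\langle\partial_1\rho,\partial_1S\rangle>0$ outside a compact subset of $\cU$.
\end{defi}

The second definition is that of the bare Lagrangian branes of \cite{CT26}.

\begin{defi}\label{DefBrane}
Let $\cL\subset\cU$ be compact and let $h:\cL\to\R$ be continuous. The set
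\begin{equation}
\Lambda=\{(z,h(z))\;|\;z\in\cL\}\subset\cU\times\R
\end{equation}
is a \textit{smooth brane} if $\cL$ is a $C^\infty$ closed connected exact Lagrangian submanifold and $h$ is a primitive. It is a \textit{brane} if it is a limit of smooth branes for the Hausdorff distance. We call $\cL$ its \textit{support}.
\end{defi}

A twist map acts on $\cU\times\R$ by the homeomorphism
\begin{equation}
F_*(z,t)=(F(z),t+S(z)),
\end{equation}
and a composition of twist maps acts by the composition of these homeomorphisms. We will check in Section \ref{SecBranes} that branes are sent to branes.

\begin{theo}\label{GeneralTheorem}
Let $F$ be a finite composition of positive twist maps of $\cU$, and let $\Lambda$ be a brane with support $\cL$. Assume that each of the sequences $(F_*^n\Lambda)_{n\geq0}$ and $(F_*^{-n}\Lambda)_{n\geq0}$ has a subsequence which converges to a brane, after translating its terms in the $\R$ direction. Then $\cL$ is the graph of $du$ for some $C^{1,1}$ function $u:M\to\R$.
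\end{theo}

The convergence hypothesis is the one used for Tonelli flows in \cite{Cha25,CT26}. It holds in particular when $F_*\Lambda$ is a translate of $\Lambda$.

\begin{cor}\label{CorBilliard}
Let $K\subset\R^{d+1}$ be a strictly convex body with smooth boundary $M$, and let $F$ be its billiard map, acting on the open unit ball bundle of $T^*M$. Every closed connected exact $C^1$ Lagrangian submanifold which is invariant under an iterate $F^n$, $n\geq1$, is a $C^1$ graph over $M$. For $d\geq2$, this applies to all periodic Lagrangian spheres.
\end{cor}

\begin{rem}
We comment on the hypotheses.
\begin{enumerate}
\item (Sign of the twist) Corollary \ref{CorTwo} is false when $\det\partial_pQ<0$. Indeed, the global twist map $F(q,p)=(q_1+p_2,q_2+p_1,p_1,p_2)$ preserves the Lagrangian torus $\{p_1=0,\ (q_2,p_2)\in\gamma\}$ for every smooth embedded essential circle $\gamma$ of the annulus. Taking products with integrable twist maps shows that positivity cannot be dropped from Theorem \ref{MainTheorem} in any dimension $d\geq2$.

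\item (Behaviour at infinity) Definitions \ref{DefTorus} and \ref{DefPositive} constrain $F$ outside a compact set, whereas no such constraint is needed for $d=1$. Our proof does not settle the following case.
\begin{quest}
Does Theorem \ref{MainTheorem} hold for a twist map such that $\langle\partial_pQ\,v,v\rangle>0$ for all $v\neq0$, without any uniformity?
\end{quest}
\end{enumerate}
\end{rem}

\subsection{Structure of the Article}

Section \ref{SecBranes} checks that $C^1$ Lagrangians define branes and that the maps above are positive. Section \ref{SecSheaves} lists the results of sheaf theory that we use. Graph selectors are constructed in Section \ref{SecSelectors}. Section \ref{SecProof} studies their behaviour under a twist map and proves the main results. Appendix \ref{AppTwo} contains the planar argument needed for Corollary \ref{CorTwo}.\\

Readers who know the sheaf-theoretic graph selector may go from the statement of Proposition \ref{BraneSelector} directly to Section \ref{SecProof}.

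\section{Branes and Positive Twist Maps}\label{SecBranes}

\begin{lem}\label{Smoothing}
\begin{enumerate}
\item If $\cL\subset\cU$ is a closed connected exact $C^1$ Lagrangian submanifold with primitive $h$, then the graph of $h$ is a brane.
\item If $\Lambda$ is a brane and $F$ is a twist map, then $F_*\Lambda$ and $F_*^{-1}\Lambda$ are branes.
\end{enumerate}
\end{lem}

\begin{proof}
1. We smooth local generating functions, as in \cite{Zeh77}. Cover $\cL$ by finitely many Darboux charts, in each of which $\cL$ is the graph of $dg$ for a $C^2$ function $g$ defined on a ball. In the first chart, replace $g$ by $(1-\chi)g+\chi\tilde g$. Here $\chi$ is a compactly supported cut-off function equal to $1$ on a slightly smaller ball, and $\tilde g$ is smooth and $C^2$-close to $g$ on $\supp\chi$. The new Lagrangian is exact and $C^1$-close to $\cL$. It is smooth over the smaller ball, and wherever $\cL$ was already smooth. Repeating this in each chart, we obtain smooth exact Lagrangians converging to $\cL$ in the $C^1$ topology. Their suitably normalized primitives converge to $h$.

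2. If $\Lambda$ is smooth, the identity $F^*\lambda=\lambda+dS$ shows that $F_*^{\pm1}\Lambda$ is the graph of a primitive on the $C^1$ Lagrangian $F^{\pm1}(\cL)$. It is a brane by the first point. The general case follows by a diagonal argument.
\end{proof}

\begin{lem}\label{Examples}
\begin{enumerate}
\item Globally and locally positive twist maps of $T^*\T^d$ are positive. Each of the two classes is stable under conjugation by the translations $(q,p)\mapsto(q,p+c)$.
\item The billiard map of Corollary \ref{CorBilliard} is conjugate by $(q,p)\mapsto(q,-p)$ to a positive twist map.
\end{enumerate}
\end{lem}

\begin{proof}
1. In the globally positive case, take $\rho=S$. Its sublevel sets are compact in $\R^{2d}/\Z^d\simeq T^*\T^d$, and $\langle\partial_1\rho,\partial_1S\rangle=\Vert p\Vert^2$. In the locally positive case, take $\rho=\Vert p\Vert^2=\Vert\partial_1S\Vert^2$, for which $\langle\partial_1\rho,\partial_1S\rangle=2\,\partial_{11}S(p,p)$. Conjugation by a translation replaces $S$ by $S\pm c\cdot(Q-q)$. This affects neither superlinearity nor $\partial_{11}S$.

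2. Every chord of $K$ is transverse to $M$ at its endpoints, and $(q,p)\mapsto(q,Q)$ is a diffeomorphism from the open unit ball bundle onto the complement of the diagonal in $M\times M$. After the conjugation, the generating function is $S=-\Vert Q-q\Vert$. The function $\rho=-\log\Vert Q-q\Vert$ has compact sublevel sets and satisfies $\partial_1\rho=\partial_1S/|S|$.
\end{proof}

\section{Sheaves}\label{SecSheaves}

\subsection{Microsupport}

Let $\kk=\Z/2\Z$. By a \textit{sheaf} on a manifold $X$ we mean an object of the bounded derived category of sheaves of $\kk$-vector spaces. Its \textit{microsupport} $\MS(\cF)$ is a closed conic subset of $T^*X$, which depends only on the $C^1$ structure of $X$ \cite[\S5.1]{KS90}. We will use the following facts from \cite{KS90}.

\begin{enumerate}[label=(S\arabic*)]
\item\label{Shalf} (Proposition 5.3.3) Let $s$ be a regular value of a $C^1$ function $\rho$. The non-zero covectors of $\MS(\kk_{\{\rho\leq s\}})$ are the $-\mu\,d\rho(x)$ with $\rho(x)=s$ and $\mu>0$.

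\item\label{Spush} (Propositions 5.4.4 and 5.4.5) Let $f:X\to Y$ be proper on the support of $\cF$. If $(y,\eta)\in\MS(Rf_*\cF)$, then $(x,f^*\eta)\in\MS(\cF)$ for some $x\in f^{-1}(y)$. A sheaf on an interval whose microsupport lies in the zero section is constant.

\item\label{Spull} (Proposition 5.4.13) Let $f:Y\to X$. If the pull-back $f^*$ kills no non-zero covector of $\MS(\cF)$, then $\MS(f^{-1}\cF)\subset f^*\MS(\cF)$.

\item\label{Ssum} (Proposition 5.4.14) If $\MS(\cF)$ and $-\MS(\cG)$ share no non-zero covector, then $\MS(\cF\otimes\cG)\subset\MS(\cF)+\MS(\cG)$. If $\MS(\cF)$ and $\MS(\cG)$ share no non-zero covector, then $\MS(R\mathcal{H}om(\cG,\cF))\subset\MS(\cF)-\MS(\cG)$.
\end{enumerate}

The next two facts are cases of the non-characteristic deformation lemma \cite[Proposition 2.7.2]{KS90}, applied respectively to the open sets $(a-\theta,b)$ and $\{t<b+\theta\chi\}$.

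\begin{enumerate}[label=(S\arabic*),resume]
\item\label{Sline} Let $\cE$ be a sheaf on $\R$ with $\MS(\cE)\subset\{\tau\,dt\;|\;\tau\geq0\}$. For $a<b\leq+\infty$, the restriction $H^*((-\infty,b);\cE)\to H^*((a,b);\cE)$ is an isomorphism.

\item\label{Sbump} Let $\cE$ be a sheaf on $Y\times\R$, let $b\in\R$, and let $\chi\geq0$ be a smooth compactly supported function on $Y$. Suppose that for all $\theta\in(-1,1)$ and $y\in\supp\chi$, the covector $dt-\theta\,d\chi$ at $(y,b+\theta\chi(y))$ is not in $\MS(\cE)$. Then the restriction
\begin{equation*}
H^*(\{t<b+\chi\};\cE)\longrightarrow H^*(\{t<b\};\cE)
\end{equation*}
is an isomorphism.
\end{enumerate}

A class $\sigma\in H^0(X;\cF)$ has at each point $x$ a \textit{germ} $\sigma_x\in\varinjlim_{V\ni x}H^0(V;\cF)$. Germs are preserved by inverse images. In the situation of \ref{Sline}, we get the implication
\begin{equation}\label{Germ}
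\sigma_b=0\quad\Longrightarrow\quad\sigma\text{ restricts to zero on }(-\infty,b+\varepsilon)\text{ for some }\varepsilon>0.
\end{equation}

\subsection{Quantization}

\begin{defi}
Let $A\subset T^*M\times\R$ be compact. A sheaf $\cF$ on $M\times\R$ is \textit{carried by} $A$ if
\begin{enumerate}[label=\roman*.]
\item every non-zero covector of $\MS(\cF)$ at a point $(q,t)$ has the form $\tau(dt-p\,dq)$, with $\tau>0$ and $(q,p,t)\in A$;
\item for some $N>0$, $\cF$ is zero on $\{t<-N\}$ and is the constant sheaf $\kk$ on $\{t>N\}$.
\end{enumerate}
\end{defi}

For instance, if $g$ is a smooth function on $M$, then $\kk_{\{t\geq g(q)\}}$ is carried by the $1$-jet of $g$.

\begin{theo}\label{Quantization}
(Guillermou's quantization theorem \cite{Gui23}) Every smooth brane carries a sheaf.
\end{theo}

Our sign convention differs from that of \cite{Gui23} by the involution $p\mapsto-p$.

\section{Graph Selectors}\label{SecSelectors}

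The constructions of this section are essentially known. The selector of a sheaf comes from \cite{Gui23}, the comparison argument is in the spirit of Tamarkin's separation theorem \cite{Tam18}, and selectors of branes are obtained by Floer theory in \cite{CT26}. We give proofs because we need sheaves carried by sets which are not smooth.

\subsection{The Selector of a Sheaf}

Let $\cF$ be carried by $A$. By \ref{Spush}, its direct image on $\R$ satisfies the assumption of \ref{Sline}. Hence the restrictions
\begin{equation}\label{Restriction}
H^0(M\times(-\infty,b);\cF)\longrightarrow H^0(M\times(a,b);\cF),\qquad a<b\leq+\infty,
\end{equation}
are isomorphisms. In particular, there is a unique class $\sigma_\cF\in H^0(M\times\R;\cF)$ which equals $1$ for large $t$.

\begin{prop}\label{Selector}
There is a Lipschitz function $u_\cF:M\to\R$ such that
\begin{equation}\label{SelectorDef}
(\sigma_\cF)_{(q,t)}=0\quad\Longleftrightarrow\quad t<u_\cF(q).
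\end{equation}
Moreover, $A$ projects onto $M$.
\end{prop}

\begin{proof}
Take $R>\max_A\Vert p\Vert$, a real number $t_0$, and a smooth curve $c:\R\to M$ with $\Vert\dot c\Vert\leq1$. The map $s\mapsto(c(s),t_0+Rs)$ pulls $\tau(dt-p\,dq)$ back to $\tau(R-p(\dot c))\,ds$, which is a positive multiple of $ds$. By \ref{Spull} and \eqref{Germ}, if the germ of $\sigma_\cF$ vanishes at one point of this curve, then it vanishes at all earlier points.

Take $c$ constant. The set of $t$ for which the germ at $(q,t)$ vanishes is then an open lower half-line, which is non-empty and bounded above. This defines $u_\cF(q)$. For a general curve, the same observation says that $s\mapsto u_\cF(c(s))-Rs$ is non-increasing. Thus $u_\cF$ is $R$-Lipschitz.

If $A$ had no point above $q$, the restriction of $\cF$ to $\{q\}\times\R$ would be constant by \ref{Spull} and \ref{Spush}. This is impossible, since it is $0$ at one end and $\kk$ at the other.
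\end{proof}

\subsection{Comparison of Selectors}

\begin{prop}\label{Comparison}
Let $\cF$ and $\cG$ be carried by $A$ and $B$. Suppose that $t'-t\leq c_0$ whenever $(z,t)\in A$ and $(z,t')\in B$. Then $u_\cG\leq u_\cF+c_0$.
\end{prop}

\begin{proof}
Choose $N>0$ such that both sheaves are zero on $\{t<-N\}$ and constant on $\{t>N\}$. Take $c_1>\max(c_0,2N)$ and $C>N+c_1$, and set $I=(c_0,c_1)$. On $M\times\R\times I$, with coordinates $(q,t,c)$, let $\cG'$ be the inverse image of $\cG$ under $(q,t,c)\mapsto(q,t)$, and let $\cF'$ be the inverse image of $\cF$ under $(q,t,c)\mapsto(q,t-c)$. We set
\begin{equation*}
\cH=R\mathcal{H}om(\cG',\cF').
\end{equation*}

The non-zero covectors of $\MS(\cF')$ have a non-zero $dc$ component, and those of $\MS(\cG')$ have none. By \ref{Ssum}, every covector of $\MS(\cH)$ has the form
\begin{equation*}
\tau(dt-dc-p\,dq)-\tau'(dt-p'dq),\qquad\tau,\tau'\geq0,
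\end{equation*}
where $(q,p,t-c)\in A$ if $\tau>0$, and $(q,p',t)\in B$ if $\tau'>0$. For it to be a non-zero multiple of $dc$, we would need $\tau=\tau'>0$ and $p=p'$. This would give $c\leq c_0$, which is excluded.

The sheaf $\cH$ is constant on $\{t>N+c_1\}$. Tensoring it with $\kk_{\{t\leq C\}}$ therefore only adds multiples of $dt$ to its microsupport, and makes its support proper over $I$. By \ref{Spush}, the direct image of $\cH\otimes\kk_{\{t\leq C\}}$ on $I$ is constant.

Over the interval $I'=I\cap(2N,+\infty)$, the support of $\cF'$ lies in $\{t>N\}$, where $\cG'=\kk$. Hence $\cH=\cF'$ over $I'$, and $\sigma_\cF$ defines a class of the direct image on $I'$. Extend this class to $I$. We obtain a morphism $\phi:\cG'\to\cF'$ on $\{t<C\}$. On the connected set $\{N+c_1<t<C\}$, it is an endomorphism of $\kk$ which equals $1$ over $I'$, hence everywhere.

Now restrict $\phi$ to a slice $c\in I$. By \eqref{Restriction}, it sends $\sigma_\cG$ to the translate of $\sigma_\cF$ by $c$. So if the germ of $\sigma_\cG$ vanishes at $(q,t)$, the germ of $\sigma_\cF$ vanishes at $(q,t-c)$. This means that $u_\cG\leq u_\cF+c$, and we let $c$ tend to $c_0$.
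\end{proof}

\subsection{The Selector of a Brane}

\begin{prop}\label{BraneSelector}
Every brane $\Lambda$ has a continuous \emph{graph selector} $u_\Lambda:M\to\R$ with the following properties.
\begin{enumerate}
\item If sheaves $\cF_j$ are carried by compact sets $A_j$ converging to $\Lambda$, then $u_{\cF_j}\to u_\Lambda$ uniformly.
\item If branes $\Lambda_j$ converge to $\Lambda$, then $u_{\Lambda_j}\to u_\Lambda$ uniformly.
\item Translating $\Lambda$ by a constant in the $\R$ direction adds this constant to $u_\Lambda$.
\end{enumerate}
Moreover, the support of $\Lambda$ projects onto $M$.
\end{prop}

\begin{proof}
Sequences as in the first point exist by Theorem \ref{Quantization}. Fix one, and fix $\varepsilon>0$. The set $\Lambda$ is compact and projects injectively to $T^*M$. Hence, for large $i$ and $j$, we have $|t-t'|\leq\varepsilon$ whenever $(z,t)\in A_i$ and $(z,t')\in A_j$. By Proposition \ref{Comparison}, the sequence $(u_{\cF_j})$ is uniformly Cauchy. Interleaving two sequences shows that its limit $u_\Lambda$ depends only on $\Lambda$.

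The second point follows from the first by a diagonal argument, and the third is clear. The last assertion follows from Proposition \ref{Selector} by passing to the limit.
\end{proof}

\section{The Birkhoff Theorem for Positive Twist Maps}\label{SecProof}

\subsection{Calibration}

The following proposition is the core of the proof. Note that the point $z$ is arbitrary, and is not assumed to lie on the Lagrangian.

\begin{prop}\label{Calibration}
Let $F$ be a positive twist map, and let $\Lambda$ be a brane, which is the graph of $h:\cL\to\R$. Let $z=(q,p)\in\cU$ and $F(z)=(Q,P)$. Then
\begin{equation}\label{Domination}
u_{F_*\Lambda}(Q)\leq u_\Lambda(q)+S(z).
\end{equation}
If equality holds, then $z\in\cL$ and $h(z)=u_\Lambda(q)$.
\end{prop}

\begin{proof}
We denote the given point by $z_0=(q_0,p_0)$ and its image by $(Q_0,P_0)$. Choose smooth branes $\Lambda_j\to\Lambda$, all contained in $\{\Vert p\Vert\leq R\}$ for some $R<r$, and sheaves $\cF_j$ carried by $\Lambda_j$.\\

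\textit{Transport of the Sheaves.} We give $\cU$ the smooth structure defined by the local coordinates $(q,Q)$. Let $\rho$ be as in Definition \ref{DefPositive}. The set $\{\Vert p\Vert\leq R\}$ is compact in $\cU$, so we can fix $s>\rho(z_0)$ such that
\begin{equation}\label{Boundary}
\Vert\partial_1S\Vert>R\quad\text{and}\quad\langle\partial_1\rho,\partial_1S\rangle>0\qquad\text{on }\{\rho\geq s\}.
\end{equation}
Set $D=\{\rho\leq s\}$. Consider the maps $\Psi,\Pi:\cU\times\R\to M\times\R$ given by
\begin{equation*}
\Psi(z,t)=(q,t-S(z)),\qquad\Pi(z,t)=(Q,t),
\end{equation*}
and define
\begin{equation}
\cE_j=\kk_{D\times\R}\otimes\Psi^{-1}\cF_j,\qquad\cG_j=R\Pi_*\cE_j.
\end{equation}
Since $D$ is compact, $\Pi$ is proper on the support of $\cE_j$. We claim that $\cG_j$ is carried by $F_*\Lambda_j$.

The map $\Psi$ is a $C^2$ diffeomorphism followed by a smooth submersion. By \ref{Shalf}, \ref{Spull} and \ref{Ssum}, every covector of $\MS(\cE_j)$ at $(z,t)$ has the form
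\begin{equation}\label{Covector}
\tau(dt-dS-p'dq)-\mu\,d\rho,\qquad\tau,\mu\geq0,
\end{equation}
where $(q,p',t-S(z))\in\Lambda_j$ if $\tau>0$, and $z\in\partial D$ if $\mu>0$. By \ref{Spush}, only the covectors whose $dq$ component vanishes contribute to $\MS(\cG_j)$. They satisfy
\begin{equation}\label{Critical}
\tau(\partial_1S+p')+\mu\,\partial_1\rho=0.
\end{equation}
Suppose that $z\in\partial D$, and take the scalar product of \eqref{Critical} with $\partial_1S$. Since $\Vert p'\Vert\leq R$, the inequalities \eqref{Boundary} force $\tau=\mu=0$. So a non-zero covector satisfying \eqref{Critical} has $\mu=0$, $\tau>0$ and $p'=-\partial_1S=p$. By \eqref{Gen} it equals $\tau(dt-P\,dQ)$, and we have $(F(z),t)\in F_*\Lambda_j$. This is the required bound on $\MS(\cG_j)$.

The sheaf $\cG_j$ is zero for very negative $t$. For large $t$, it is the direct image of $\kk_{D\times\R}$. For $Q\in M$, the fibre $Y_Q=F^{-1}(T_Q^*M\cap\cU)$ is homeomorphic to an open ball. The restriction of $\rho$ to $Y_Q$ has compact sublevel sets, and by \eqref{Boundary} it has no critical point in $\{\rho\geq s\}$. Hence $D\cap Y_Q$ is a deformation retract of $Y_Q$, and is contractible. By proper base change, the natural morphism $\kk\to R\Pi_*\kk_{D\times\R}$ is an isomorphism. This proves the claim.

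Since $F_*\Lambda_j\to F_*\Lambda$, Proposition \ref{BraneSelector} gives
\begin{equation}\label{Limits}
u_{\cF_j}\longrightarrow u_\Lambda\quad\text{and}\quad u_{\cG_j}\longrightarrow u_{F_*\Lambda}.
\end{equation}
Let $\sigma_j\in H^0(\cU\times\R;\cE_j)=H^0(M\times\R;\cG_j)$ be the class induced by $\sigma_{\cF_j}$. It equals $1$ for large $t$, so it corresponds to $\sigma_{\cG_j}$. Its germ at $(z_0,t)$ is the germ of $\sigma_{\cF_j}$ at $(q_0,t-S(z_0))$. Thus
\begin{equation}\label{GermAtZ}
(\sigma_j)_{(z_0,t)}=0\quad\Longleftrightarrow\quad t<u_{\cF_j}(q_0)+S(z_0).
\end{equation}

\textit{The Inequality.} From now on we restrict $\cE_j$ and $\sigma_j$ to $Y\times\R$, where $Y=Y_{Q_0}$. By proper base change, the direct image of this restriction on $\R$ is the restriction of $\cG_j$ to $\{Q_0\}\times\R$. Therefore \eqref{Germ} and \eqref{SelectorDef} give
\begin{equation}\label{Vanishing}
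\sigma_j=0\ \text{ in }H^0(Y\times(-\infty,b);\cE_j)\qquad\text{for all }b<u_{\cG_j}(Q_0).
\end{equation}
Together with \eqref{GermAtZ}, this yields $u_{\cG_j}(Q_0)\leq u_{\cF_j}(q_0)+S(z_0)$. We obtain \eqref{Domination} from \eqref{Limits}.\\

\textit{The Equality Case.} Suppose that
\begin{equation*}
a:=u_{F_*\Lambda}(Q_0)=u_\Lambda(q_0)+S(z_0),
\end{equation*}
and, for a contradiction, that $(q_0,p_0,u_\Lambda(q_0))\notin\Lambda$. We will extend the vanishing \eqref{Vanishing} above the level $a$ near $z_0$.

Near $z_0$, we use $q$ as a coordinate on $Y$. Since $z_0$ is interior to $D$, the sheaf $\cE_j$ is there the inverse image of $\cF_j$ under the local diffeomorphism $(q,t)\mapsto(q,t-S(q,Q_0))$. So a covector $dt-\xi\,dq$ at $(q,t)$ can belong to its microsupport only if
\begin{equation}\label{Test}
\big(q,\ \xi-\partial_1S(q,Q_0),\ t-S(q,Q_0)\big)\in\Lambda_j.
\end{equation}
For $(q,\xi,t)=(q_0,0,a)$, the left-hand side is $(q_0,p_0,u_\Lambda(q_0))$, which is at positive distance from $\Lambda$. Hence there are a neighbourhood $V$ of $z_0$ in $Y$ and a number $\varepsilon>0$, both independent of $j$, such that \eqref{Test} fails for all large $j$ whenever
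\begin{equation*}
q\in V,\qquad\Vert\xi\Vert\leq\varepsilon,\qquad|t-a|\leq2\varepsilon.
\end{equation*}

Choose a smooth function $\chi$ with compact support in $V$ such that $0\leq\chi\leq\varepsilon$, $\Vert d\chi\Vert\leq\varepsilon$ and $\chi(z_0)>0$. Set $b=a-\frac12\chi(z_0)$. For large $j$, the assumption of \ref{Sbump} is satisfied, and $b<u_{\cG_j}(Q_0)$ by \eqref{Limits}. By \eqref{Vanishing}, the class $\sigma_j$ vanishes on $\{t<b\}$. By \ref{Sbump}, it also vanishes on $\{t<b+\chi\}$. Then \eqref{GermAtZ} gives
\begin{equation*}
u_{\cF_j}(q_0)+S(z_0)\geq b+\chi(z_0)=a+\tfrac12\chi(z_0).
\end{equation*}
The left-hand side converges to $a$, which is a contradiction. We conclude that $(z_0,u_\Lambda(q_0))\in\Lambda$.
\end{proof}

\begin{defi}
Let $\Lambda$ be a brane, which is the graph of $h:\cL\to\R$. Its \textit{defect} at a point $z=(q,p)\in\cL$ is
\begin{equation}
\delta_\Lambda(z)=h(z)-u_\Lambda(q).
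\end{equation}
\end{defi}

By Proposition \ref{BraneSelector}, the defect does not change when $\Lambda$ is translated in the $\R$ direction. It is also continuous in the pair $(\Lambda,z)$. Indeed, if $\Lambda_j\to\Lambda$, $(z_j,t_j)\in\Lambda_j$ and $z_j\to z$, then every limit point of $(z_j,t_j)$ lies in $\Lambda$, so that $t_j\to h(z)$.

\begin{cor}\label{Monotone}
Let $F$ be a positive twist map, and let $z$ be a point of the support of a brane $\Lambda$. Then
\begin{equation}
\delta_{F_*\Lambda}(F(z))\geq\delta_\Lambda(z),
\end{equation}
and equality implies that both sides are zero.
\end{cor}

\begin{proof}
The difference of the two sides is $u_\Lambda(q)+S(z)-u_{F_*\Lambda}(Q)$, and we apply Proposition \ref{Calibration}.
\end{proof}

\subsection{Setting and Notations}

We now work under the assumptions of Theorem \ref{GeneralTheorem}. Write $F=F_m\circ\dots\circ F_1$, and extend the factors to an $m$-periodic sequence $(F_i)_{i\in\Z}$ of positive twist maps, with generating functions $S_i$. Define branes $\Lambda_i$ by
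\begin{equation}
\Lambda_0=\Lambda,\qquad\Lambda_i=(F_i)_*\Lambda_{i-1}\quad\text{for }i\in\Z,
\end{equation}
and let $u_i$ be their graph selectors. Given $z_0\in\cL$, we define its orbit $z_i=(q_i,p_i)$ by $z_i=F_i(z_{i-1})$, and we set $\delta_i=\delta_{\Lambda_i}(z_i)$. By Corollary \ref{Monotone}, the sequence $(\delta_i)_{i\in\Z}$ is non-decreasing.

As in \cite{AV17,Cha25}, we first determine the defect at the two ends of the orbit.

\subsection{Study of Limit Points}

\begin{prop}\label{LimitPoints}
The sequence $\delta_i$ tends to $0$ as $i\to+\infty$ and as $i\to-\infty$.
\end{prop}

\begin{proof}
By assumption, there are multiples $i_k\to+\infty$ of $m$ such that translates of $\Lambda_{i_k}$ converge to a brane $\Lambda_\infty$. After passing to a subsequence, $z_{i_k}$ converges to a point $z_\infty$ of its support. Since $F_{i_k+1}=F_1$, the continuity of the defect gives
\begin{equation*}
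\delta_{i_k}\longrightarrow\delta_{\Lambda_\infty}(z_\infty)\quad\text{and}\quad\delta_{i_k+1}\longrightarrow\delta_{(F_1)_*\Lambda_\infty}(F_1(z_\infty)).
\end{equation*}
The sequence $(\delta_i)$ is monotone, so both limits are equal to $\lim_{i\to+\infty}\delta_i$. By the equality case of Corollary \ref{Monotone}, they are zero. The same proof applies with $i_k\to-\infty$.
\end{proof}

\subsection{Study of all Points}

\begin{prop}\label{AllPoints}
For every $z_0=(q_0,p_0)\in\cL$, the function $u_0$ is differentiable at $q_0$ and $du_0(q_0)=p_0$. More precisely, in the charts of a fixed finite atlas,
\begin{equation}\label{Quadratic}
|u_0(q)-u_0(q_0)-p_0\cdot(q-q_0)|\leq C\Vert q-q_0\Vert^2\qquad\text{for }\Vert q-q_0\Vert\leq\varepsilon,
\end{equation}
where $C$ and $\varepsilon>0$ do not depend on $z_0$.
\end{prop}

\begin{proof}
By monotonicity and Proposition \ref{LimitPoints}, all the $\delta_i$ vanish. Hence \eqref{Domination} is an equality at each step of the orbit. Express $S_0$ near $z_{-1}$, and $S_1$ near $z_0$, in their local coordinates $(q,Q)$. For $q$ close to $q_0$, two applications of \eqref{Domination} give
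\begin{equation}
u_1(q_1)-S_1(q,q_1)\ \leq\ u_0(q)\ \leq\ u_{-1}(q_{-1})+S_0(q_{-1},q),
\end{equation}
with equalities at $q=q_0$. The two bounds are $C^2$ functions of $q$, and by \eqref{Gen} both have differential $p_0$ at $q_0$. Taylor's formula gives \eqref{Quadratic}. The constants are uniform because $z_0$ and $z_{-1}$ range over compact subsets of $\cU$.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{GeneralTheorem}]
The set $\cL$ projects onto $M$ by Proposition \ref{BraneSelector}. By Proposition \ref{AllPoints}, $u_0$ is therefore differentiable everywhere, and $\cL$ is the graph of $du_0$. The estimate \eqref{Quadratic} holds at every point of $M$ with uniform constants, which implies that $du_0$ is Lipschitz \cite[Proposition 4.11.3]{Fat08}.
\end{proof}

We record the case of invariant submanifolds.

\begin{prop}\label{Invariant}
Let $F$ be a finite composition of positive twist maps of $\cU$. Every closed connected exact $C^1$ Lagrangian submanifold $\cL\subset\cU$ such that $F(\cL)=\cL$ is a $C^1$ graph over $M$.
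\end{prop}

\begin{proof}
The graph $\Lambda$ of a primitive is a brane by Lemma \ref{Smoothing}. The set $F_*\Lambda$ is the graph of another primitive on the connected manifold $\cL$, so it is a translate of $\Lambda$. By Theorem \ref{GeneralTheorem}, $\cL$ is a Lipschitz graph. It thus has no non-zero vertical tangent vector, and its projection to $M$ is a $C^1$ diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
The projection $\cL\to\T^d$ is a map of non-zero degree between tori. Its degree is the determinant of its action on $H^1$, so it induces an isomorphism on $H^1(\,\cdot\,;\R)$. Hence there is $c\in\R^d$ such that $(p-c)\,dq$ is exact on $\cL$. The translation $(q,p)\mapsto(q,p-c)$ sends $\cL$ to an exact Lagrangian torus. By Lemma \ref{Examples}, it conjugates $F$ to a composition of positive twist maps. We conclude with Proposition \ref{Invariant}.
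\end{proof}

\begin{proof}[Proof of Corollary \ref{CorTwo}]
By Proposition \ref{Dichotomy} below, one of the maps $F$ and $F^{-1}$ is globally positive. They have the same invariant tori, so Theorem \ref{MainTheorem} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorRes}]
By Theorem \ref{MainTheorem}, the projection $\cL\to\T^d$ has degree zero. Its action on $H^1(\,\cdot\,;\Z)$ therefore kills some $k\in\Z^d\setminus\{0\}$. In other words, the map $k\cdot q:\cL\to\R/\Z$ lifts to a continuous function $\theta:\cL\to\R$. The function $k\cdot(Q-q)-\theta\circ F+\theta$ is continuous and integer-valued on $\cL$, so it is a constant $l$. Summing along an orbit gives
\begin{equation*}
|k\cdot(q_n-q_0)-ln|\leq\max\theta-\min\theta.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorBilliard}]
The involution $(q,p)\mapsto(q,-p)$ preserves exactness and sends graphs to graphs. By Lemma \ref{Examples}, it conjugates $F^n$ to a composition of positive twist maps, and Proposition \ref{Invariant} applies. For $d\geq2$, a Lagrangian sphere is simply connected, hence exact.
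\end{proof}

\appendix

\section{Twist Maps of $T^*\T^2$}\label{AppTwo}

\begin{prop}\label{Dichotomy}
Let $F$ be a global twist map of $T^*\T^2$ with $\det\partial_pQ>0$. Then $F$ or $F^{-1}$ is globally positive.
\end{prop}

\begin{proof}
For $Q\in\R^2$, let $g=S(\cdot,Q)$, so that $\nabla g=-p$. For every $L>0$, the displacement $Q-q$ is bounded on the compact set $\{\Vert p\Vert\leq L\}$. So there is $R_L$, independent of $Q$, such that
\begin{equation}\label{Proper}
\Vert\nabla g(q)\Vert\geq L\qquad\text{whenever }\Vert q-Q\Vert\geq R_L.
\end{equation}

\textit{The Degree of the Gradient.} The self-map $(q,p)\mapsto(Q,p)$ of $\T^2\times\R^2$ is properly homotopic to the identity, through the maps $(q+\theta(Q-q),p)$ with $0\leq\theta\leq1$. It therefore has degree $1$. Since $\det\partial_pQ>0$, the global coordinates $(Q,v)$, where $v=Q-q$, are positively oriented. In these coordinates the map reads $(Q,v)\mapsto(Q,-\nabla g(Q-v))$. It follows that the proper map $\nabla g:\R^2\to\R^2$ has degree $1$.\\

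\textit{A One-Sided Bound.} Choose $C$ such that $|S|<C$ on the compact set $\{p=0\}$. All critical values of $g$ lie in $(-C,C)$. By \eqref{Proper}, $\Vert\nabla g\Vert$ is bounded away from zero on $\{|g|\geq C\}$. The flow of $\nabla g/\Vert\nabla g\Vert^2$ then shows that $\{g\leq C\}$ and $\{g\geq-C\}$ are deformation retracts of $\R^2$.

Let $W=\{g\leq-C\}$. After a small perturbation with compact support in $\{|g|<C\}$, the function $g$ has finitely many critical points, all non-degenerate. Morse theory gives
\begin{equation*}
\chi(\R^2,W)=\deg\nabla g=1,
\end{equation*}
where $\chi$ is the Euler characteristic. So $W$ has finitely generated homology and $\chi(W)=0$.

If $W$ is empty, then $g\geq-C$. Otherwise, the planar surface $W$ has $H_1(W)\neq0$, and its interior contains a simple closed curve whose inner disc is not contained in $W$. The connected set $\{g\geq-C\}$ meets this disc and avoids the curve, so it is bounded. Then $g$ attains its maximum, which is a critical value, and $g\leq C$.\\

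\textit{Superlinearity.} Suppose that $g\geq-C$, and let $\Vert q-Q\Vert\geq R_L$. Follow the descending gradient line from $q$ at unit speed. By \eqref{Proper}, $g$ decreases at rate at least $L$ until the line reaches the ball of radius $R_L$ around $Q$. It does reach this ball, because $g$ is bounded below. Hence
\begin{equation*}
S(q,Q)\geq-C+L\big(\Vert q-Q\Vert-R_L\big).
\end{equation*}
If $g\leq C$, the same estimate holds for $-S$. In particular, the two cases exclude each other. Each of them is a closed condition on $Q$, so the same case occurs for all $Q\in\R^2$.

In the first case, $F$ is globally positive. In the second, so is $F^{-1}$, whose generating function is $(q,Q)\mapsto-S(Q,q)$.
\end{proof}

\end{document}
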